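\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\scrH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Cum}{\operatorname{Cum}}

\begin{document}
\title{On the Rate of Multiple Mixing for Cartan Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
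Let $G$ be a semisimple linear Lie group acting on a probability space, and $A$ a maximal split Cartan subgroup. We adapt the method of Burger and Edwards to prove that if pair correlations along $A$ decay like $\|\Ad a\|^{-\delta}$, where $\delta\le\frac12$, then the correlations of every order decay with every exponent less than $\delta$. Three derivatives of the test functions suffice for all orders. In particular, the best exponent of $k$-fold mixing for the diagonal group on $\SL(n,\RR)/\SL(n,\ZZ)$, $n\ge3$, is $\frac12$ for all $k$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $G$ be a connected, non-compact, semisimple linear Lie group acting by measure-preserving transformations on a standard probability space $(X,\mu)$, and write $(gf)(x)=f(g^{-1}x)$. Bounds for the correlations $\int_X(g_1f_1)\cdots(g_kf_k)\,d\mu$ control the moments of ergodic averages. They are the basis of a number of limit theorems in homogeneous dynamics and the geometry of numbers, cf.\ Bj\"orklund and Gorodnik \cite{BG1,BG2}. Mozes \cite{Mozes} proved that a mixing action of $G$ is mixing of all orders. For $k=2$ the speed of mixing is a question about matrix coefficients, and precise answers are available, cf.\ \cite{HoweTan,Oh,Ratner}.

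Effective results for $k\ge3$ were obtained by Dolgopyat \cite{Dolgopyat} for partially hyperbolic systems, and by Konstantoulas \cite{Konst} for certain actions of Cartan subgroups. Bj\"orklund, Einsiedler, and Gorodnik \cite{BEG} then showed that if the action has a strong spectral gap, then for every $k$ there is a $\delta_k>0$ such that, for suitable smooth functions,
\begin{equation}\label{BEG}
\Big|\int_X\prod_{i=1}^k g_if_i\,d\mu-\prod_{i=1}^k\int_Xf_i\,d\mu\Big|\ll_{f_1,\ldots,f_k}\Big(\min_{i\ne j}\|\Ad(g_i^{-1}g_j)\|\Big)^{-\delta_k}.
\end{equation}
Their exponents come from an induction on $k$, and tend to zero as $k$ grows. Recently Z.~J.~Wang \cite{Wang} used fractional cohomological equations to obtain explicit rates and Sobolev orders for partially hyperbolic algebraic actions.

These works leave open whether the exponent really deteriorates with the order, or is already determined by the case $k=2$. We consider this problem for elements $g_i$ of a maximal split Cartan subgroup $A$. For a single Anosov map there is no deterioration, because the transfer operator has a spectral gap, cf.\ \cite{KotaniSunada}. If $\dim A\ge2$, there is a geometric difficulty. The usual argument sorts the $g_i$ by the values of a root and draws its saving from one gap between consecutive values. For large $k$, all these gaps can be much smaller than the distances between the $g_i$. We know of no earlier bound in rank at least two whose exponent stays away from zero as $k\to\infty$.

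Our tool comes from Edwards' work \cite{Edwards} on translates of horospheres, which builds on Burger \cite{Burger}. There, the center of the enveloping algebra gives a differential equation for a translated horospherical average. Smoothness along the horosphere makes the inhomogeneous term exponentially small, and solving the equation shows that the average decays as fast as the matrix coefficients do. We use this mechanism to draw a saving from \emph{all} the gaps at once.

\subsection{Main Results}
Write $A=\exp\fa$, and let $\Sigma$ be the set of restricted roots of $\fa$. For $H\in\fa$ we put
\[
|H|=\max_{\alpha\in\Sigma}\alpha(H),\qquad \|\exp H\|=e^{|H|}.
\]
Then $|\cdot|$ is a norm on $\fa$, and $\|a\|$ is the operator norm of $\Ad a$ for the usual inner product on the Lie algebra $\fg$ of $G$. Given $a_1,\ldots,a_k\in A$, let
\[
\fN=\min_{i\ne j}\|a_i^{-1}a_j\|,\qquad \fM=\max_{i,j}\|a_i^{-1}a_j\|.
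\]

Fix a basis of $\fg$. We denote by $C_b^m(X)$ the space of $C^m$-vectors $f$ of $L^2(X)$ such that $Df\in L^\infty(X)$ for every monomial $D$ of degree between $0$ and $m$ in this basis. The sum of the norms $\|Df\|_\infty$ is denoted $\|f\|_{C^m}$, and $C_b^\infty(X)=\bigcap_mC_b^m(X)$. Thus only regularity along the orbits of $G$ is required. The joint cumulant of $F_1,\ldots,F_k\in L^\infty(X)$ is
\begin{equation}\label{CUMDEF}
\Cum(F_1,\ldots,F_k)=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!\prod_{I\in\mathcal P}\int_X\prod_{i\in I}F_i\,d\mu,
\end{equation}
where $\mathcal P$ runs over the partitions of $\{1,\ldots,k\}$. For $k=2$ this is the covariance.

\begin{defn}
We call $\delta>0$ a \emph{mixing exponent} for the action if, for all $f_1,f_2\in C_b^\infty(X)$,
\[
|\Cum(af_1,f_2)|\ll_{f_1,f_2}\|a\|^{-\delta}\qquad\forall a\in A.
\]
\end{defn}

Mixing exponents exist for all ergodic actions of simple groups of real rank at least two \cite{Oh}, for quotients of groups without compact factors by irreducible lattices (cf.\ \cite{KelmerSarnak}), and for the ergodic $\SL(2,\RR)$-invariant algebraic measures on moduli spaces of translation surfaces \cite{AvilaGouezel}.

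\begin{thm}\label{main1}
Let $\delta\in(0,\frac12]$ be a mixing exponent for the action, and let $0<\gamma<\delta$. There is a constant $C=C(G,\delta,\gamma)$ such that for all $k\ge2$, $f_1,\ldots,f_k\in C_b^3(X)$, and $a_1,\ldots,a_k\in A$,
\begin{equation}\label{MAINCUM}
|\Cum(a_1f_1,\ldots,a_kf_k)|\le C^kk!\,\fM^{-\gamma}\prod_{i=1}^k\|f_i\|_{C^3}
\end{equation}
and
\begin{equation}\label{MAINMIX}
\Big|\int_X\prod_{i=1}^ka_if_i\,d\mu-\prod_{i=1}^k\int_Xf_i\,d\mu\Big|\le C^kk!\,\fN^{-\gamma}\prod_{i=1}^k\|f_i\|_{C^3}.
\end{equation}
\end{thm}

\begin{remark}\label{rem:sharp}
Let $\delta_k^*$ be the supremum of the exponents for which \eqref{BEG} holds with $g_i\in A$ and $f_i\in C_b^\infty(X)$. Taking $f_3=\cdots=f_k=1$, with $g_3,\ldots,g_k$ far from each other and from $g_1,g_2$, shows that $\delta_k^*\le\delta_2^*$. Theorem \ref{main1} therefore gives
\[
\min\{\delta_2^*,\tfrac12\}\le\delta_k^*\le\delta_2^*\qquad\forall k\ge2.
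\]
So the exponents are always bounded below independently of $k$, and they are all equal when $\delta_2^*\le\frac12$.
\end{remark}

For the space of lattices, this determines the exponent.

\begin{cor}\label{SLn}
Let $G=\SL(n,\RR)$, $n\ge3$. For every ergodic action, \eqref{MAINCUM} and \eqref{MAINMIX} hold for all $\gamma\in(0,\frac12)$. If $X=G/\SL(n,\ZZ)$, $k\ge2$, and $\gamma>\frac12$, then \eqref{MAINMIX} is false, even with an arbitrary constant and with $C^m$ in place of $C^3$ for an arbitrary $m$.
\end{cor}

The uniformity in $k$ persists for H\"older functions. Let $d$ be a left-invariant Riemannian distance on $G$, and for $0<\theta<1$ put
\[
\|f\|_{C^\theta}=\|f\|_\infty+\sup_{0<d(g,e)\le1}d(g,e)^{-\theta}\|gf-f\|_\infty.
\]

\begin{cor}\label{Holder}
If $0<\gamma<\theta\delta/3$, then Theorem \ref{main1} holds with $C^\theta$ in place of $C^3$, with $C$ depending also on $\theta$.
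\end{cor}

The explicit dependence on $k$ in \eqref{MAINCUM} also gives a power saving in the central limit theorem of \cite{BG1} for Cartan actions. Let $r=\dim\fa$. For a Borel set $B\subset\fa$ of Lebesgue measure $|B|\in(0,\infty)$, write $S_Bf=\int_B\exp(H)f\,dH$.

\begin{cor}\label{CLT}
Suppose that the action has a mixing exponent. Let $f\in C_b^3(X)$ be real with mean zero, and let $\sigma>0$. There are $c_1,c_2>0$ such that for every $B$ with $\|S_Bf\|_{L^2}^2\ge\sigma^2|B|$, the function $Z=S_Bf/\|S_Bf\|_{L^2}$ satisfies
\[
\sup_{x\in\RR}\Big|\mu(Z\le x)-\frac1{\sqrt{2\pi}}\int_{-\infty}^xe^{-s^2/2}\,ds\Big|\le c_1|B|^{-\frac1{4r+2}}
\]
and
\[
\mu(|Z|\ge x)\le2\exp\Big(-c_2\min\big\{x^2,(x|B|^{1/2})^{\frac1{r+1}}\big\}\Big)\qquad\forall x\ge0.
\]
\end{cor}

Along a given one-parameter subgroup, matrix coefficients may decay much faster than $\|a\|^{-1/2}$. Our second theorem shows that the higher correlations then decay at this faster rate too, provided that the smoothness is allowed to depend on $k$. Let $g_t=\exp(tY)$, where $0\ne Y\in\fa$, and let $K$ be a maximal compact subgroup of $G$. As in \cite{Edwards}, we call $\eta>0$ a \emph{rate of decay} for $g_t$ in a unitary representation $(\pi,\scrH)$ if, for some $q\ge0$ and all $K$-finite $u,v\in\scrH$ and $t\in\RR$,
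\[
|\langle\pi(g_t)u,v\rangle|\ll\|u\|\|v\|\big(\dim\langle\pi(K)u\rangle\dim\langle\pi(K)v\rangle\big)^{1/2}(1+|t|)^qe^{-\eta|t|}.
\]
Let $L_0^2(X)$ be the space of functions in $L^2(X)$ with mean zero.

\begin{thm}\label{main2}
Let $\eta$ be a rate of decay for $g_t$ in $L_0^2(X)$. There exists $W\ge0$, and for every $k\ge2$ there exist $m$ and $C$, such that
\[
|\Cum(g_{t_1}f_1,\ldots,g_{t_k}f_k)|\le C(1+L)^{kW}e^{-\eta L}\prod_{i=1}^k\|f_i\|_{C^m}
\]
for all $f_i\in C_b^m(X)$ and $t_i\in\RR$, where $L=\max_{i,j}|t_i-t_j|$. The same bound holds for $\big|\int_X\prod_ig_{t_i}f_i\,d\mu-\prod_i\int_Xf_i\,d\mu\big|$ with $L=\min_{i\ne j}|t_i-t_j|$.
\end{thm}

\begin{remark}
Factors of $g_i$ lying in a compact set may be absorbed into $f_i$, so Theorem \ref{main1} extends to non-split Cartan subgroups. Two questions are not answered here. We do not obtain a uniform exponent for arbitrary tuples in $G$, such as tuples in a unipotent subgroup. Nor do we know whether $\delta_k^*=\delta_2^*$ when $r\ge2$ and $\delta_2^*>\frac12$.
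\end{remark}

\subsection{Outline of Article}
Section \ref{Prelims} prepares two reductions. The first restricts the action to the copy of $\SL(2,\RR)$ attached to a root, as is done for pair correlations in \cite{HoweTan,Oh}. The second expresses cumulants through the centered moments of Statulevi\v cius \cite{SS}. These are built by alternately translating a function of mean zero and multiplying it by one of the $f_i$.

We therefore need a norm for which translation contracts at the full rate and multiplication is bounded. The estimates of \cite{Edwards} give the rate, but they lose derivatives each time they are applied. In Section \ref{Formulas} we solve the Burger--Edwards equation for $\SL(2,\RR)$ so as to bound the solution and its derivative at the same cost. In Section \ref{Sobolev} this gives a contraction with no loss of derivatives (Proposition \ref{Contraction}), which is the main step. Our norm is modelled on the anisotropic norms of hyperbolic dynamics \cite{BKL,GL}. Tsujii \cite{Tsujii} proved a related estimate for contact Anosov flows; ours needs no compactness and no smooth structure on $X$.

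Theorem \ref{main1} and its corollaries are proved in Section \ref{Proof1}. In Section \ref{Proof2} we prove Theorem \ref{main2}, using Edwards' formula for general $G$.

\section{Preliminaries}\label{Prelims}

\subsection{Structure Theory}
For $\alpha\in\Sigma$, let $Y_\alpha\in\fa$ be orthogonal to $\ker\alpha$ for the Killing form, with $\alpha(Y_\alpha)=1$. By \cite[Proposition 6.52]{Knapp2}, there are $U_\alpha\in\fg_\alpha$ and $V_\alpha\in\fg_{-\alpha}$ such that $(Y_\alpha,U_\alpha,V_\alpha)$ satisfies the same relations
\[
[Y,U]=U,\qquad[Y,V]=-V,\qquad[U,V]=2Y
\]
as the basis
\[
Y=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\qquad U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad V=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
of $\mathfrak{sl}(2,\RR)$. Since $G$ is linear, we obtain a homomorphism $\iota_\alpha:\SL(2,\RR)\to G$. Its image commutes with $\exp(\ker\alpha)$.

\begin{lem}\label{Root}
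For every $H\in\fa$ there is an $\alpha\in\Sigma$ with $\alpha(H)=|H|$ and $|Y_\alpha|=1$.
\end{lem}

\begin{proof}
Choose the positive roots so that $H$ is dominant. The maximum of $\beta(H)$ over $\beta\in\Sigma$ is attained at the highest root $\alpha$ of some irreducible component of $\Sigma$. No root of this component is longer than $\alpha$, whether or not the component is reduced, and all other roots are orthogonal to $\alpha$. Hence $\beta(Y_\alpha)=\langle\beta,\alpha\rangle/\langle\alpha,\alpha\rangle\le1$ for all $\beta\in\Sigma$, with equality for $\beta=\alpha$.
\end{proof}

\subsection{Representation Theory}\label{RepSec}
The following notation is used both for $G$ and for $\SL(2,\RR)$, where the basis is $Y,U,V$. Let $(\pi,\scrH)$ be a unitary representation with space of smooth vectors $\scrH^\infty$. For $v\in\scrH^\infty$ and $m\ge0$, put
\[
\|v\|_m^2=\sum_{\deg D\le m}\|Dv\|^2,\qquad\|v\|_{-m}=\sup\{|\langle v,\phi\rangle|:\phi\in\scrH^\infty,\ \|\phi\|_m\le1\},
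\]
where $D$ runs over monomials in the basis. The operators $\pi(g)$ are bounded for these norms, uniformly for $g$ in a compact set. If $D$ is an element of order at most $d$ of the enveloping algebra, then
\begin{equation}\label{ORDER}
\|Dv\|_{s-d}\ll_{D,s}\|v\|_s\qquad\forall s\in\ZZ.
\end{equation}
Let $\Delta=1-\sum Z^2$, the sum being over the basis. By Nelson \cite{Nelson}, $\Delta$ is a bijection of $\scrH^\infty$. We shall use the estimate
\begin{equation}\label{ELLIPTIC}
\|v\|_{s+2}\ll_s\|\Delta v\|_s\qquad\text{for }s=-1\text{ and for }s\in2\ZZ.
\end{equation}
For $s=-1$ this follows from $\|v\|_1^2=\langle\Delta v,v\rangle$. For even $s\ge0$ it is in \cite[\S6]{Nelson}, and for even $s<0$ it follows by duality. None of these constants depends on $\pi$. If $\pi$ is written as a direct integral of irreducible representations, then $\|v\|_m^2$, $m\ge0$, is the integral of the corresponding quantities for the components of $v$, cf.\ \cite[Section 2.3]{Edwards}.

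Now let $\scrH=L^2(X)$, and write $Qv=v-\int_Xv\,d\mu$. If $f\in C_b^\infty(X)$, then multiplication by $f$ preserves $\scrH^\infty$ and obeys the Leibniz rule, since the difference quotients of $f$ are uniformly bounded and converge in measure. Convolution with a smooth approximate identity shows that $C_b^\infty(X)$ is dense in $L^2(X)$. It also shows that every $f\in C_b^m(X)$ is an $L^2$-limit of functions $f'\in C_b^\infty(X)$ with $\|f'\|_{C^m}\le2\|f\|_{C^m}$. It is therefore enough to prove Theorems \ref{main1} and \ref{main2} for $f_i\in C_b^\infty(X)$.

\subsection{Decay of Matrix Coefficients}
The Casimir element of $\mathfrak{sl}(2,\RR)$ is
\begin{equation}\label{CASIMIR}
\Omega=Y^2+Y+VU.
\end{equation}
In an irreducible unitary representation of $\SL(2,\RR)$ it acts as a real scalar $\omega$. By Bargmann's classification \cite[Chapter XVI.1]{Knapp1}, the representations with $-\frac14<\omega<0$ form the complementary series. They are spherical, and $\omega=s^2-s$ with $0<s<\frac12$.

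\begin{defn}
Let $0<\delta\le\frac12$. A unitary representation of $\SL(2,\RR)$ has \emph{gap $\delta$} if almost every irreducible component is non-trivial and satisfies $\omega\notin(\delta^2-\delta,0)$.
\end{defn}

\begin{lem}\label{Gap}
If $\delta\in(0,\frac12]$ is a mixing exponent and $|Y_\alpha|=1$, then the representation of $\SL(2,\RR)$ on $L_0^2(X)$ given by $\iota_\alpha$ has gap $\delta$.
\end{lem}

\begin{proof}
Give the trivial representation the parameter $s=0$. For $0\le s<\frac12$ and $t\ge0$, the value at $\exp(tY)$ of the spherical function with parameter $s$ is
\[
\frac1{2\pi}\int_0^{2\pi}(e^t\cos^2\vartheta+e^{-t}\sin^2\vartheta)^{-s}\,d\vartheta\ge e^{-st}.
\]
The spherical functions of the principal series are uniformly $O((1+t)e^{-t/2})$.

If the lemma fails, then for some $s_0<\delta$ the components with parameter $s\le s_0$ form a non-zero subrepresentation, and this has non-zero $\SO(2)$-invariant vectors. By density, some $\SO(2)$-invariant $f\in C_b^\infty(X)\cap L_0^2(X)$ has a non-zero projection to it. Hence, for some $c>0$,
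\[
\langle\exp(tY_\alpha)f,f\rangle\ge ce^{-s_0t}-O\big((1+t)e^{-t/2}\big).
\]
Since $\|\exp(tY_\alpha)\|=e^t$, the left-hand side is $O(e^{-\delta t})$. This is a contradiction.
\end{proof}

\subsection{Cumulants}
Let $F_1,\ldots,F_k\in L^\infty(X)$. The relation inverse to \eqref{CUMDEF} is
\begin{equation}\label{MOMENTS}
\int_XF_1\cdots F_k\,d\mu=\sum_{\mathcal P}\prod_{I\in\mathcal P}\Cum(F_i:i\in I).
\end{equation}
Counting the ways of cutting a permutation of $\{1,\ldots,k\}$ into consecutive pieces gives
\begin{equation}\label{COUNT}
\sum_{\mathcal P}|\mathcal P|!\prod_{I\in\mathcal P}|I|!=2^{k-1}k!.
\end{equation}
For $I=\{i_1<\cdots<i_p\}$, the \emph{centered moment} (or Boolean cumulant) is
\[
b(I)=\int_XF_{i_1}Q\Big(F_{i_2}Q\big(\cdots Q(F_{i_p})\big)\Big)\,d\mu.
\]
The next lemma is a form of the formula of Statulevi\v cius that expresses cumulants in centered moments, cf.\ \cite[Chapter 1]{SS}. We include a proof.

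\begin{lem}\label{Boolean}
Let $t_1\le\cdots\le t_k$ and $\gamma>0$. Suppose that
\[
|b(I)|\le e^{-\gamma(t_{\max I}-t_{\min I})}\prod_{i\in I}M_i
\]
for all non-empty $I\subset\{1,\ldots,k\}$. Then
\[
|\Cum(F_1,\ldots,F_k)|\le4^kk!\,e^{-\gamma(t_k-t_1)}M_1\cdots M_k.
\]
\end{lem}

\begin{proof}
Put $m(I)=\int_X\prod_{i\in I}F_i\,d\mu$ and $m(\emptyset)=1$. Inserting $v=Qv+\int_Xv\,d\mu$ between consecutive factors gives
\begin{equation}\label{INTERVALS}
m(I)=\sum b(J_1)\cdots b(J_q),
\end{equation}
the sum being over the $2^{|I|-1}$ ways of cutting $I$ into consecutive pieces $J_1,\ldots,J_q$. Substituting this into \eqref{CUMDEF} and using \eqref{COUNT}, we obtain universal integers $c(\mathcal P)$ with
\begin{equation}\label{CUMB}
\Cum(F_1,\ldots,F_k)=\sum_{\mathcal P}c(\mathcal P)\prod_{J\in\mathcal P}b(J),\qquad\sum_{\mathcal P}|c(\mathcal P)|\le4^kk!.
\end{equation}

Fix $1\le j<k$, and say that $J$ \emph{crosses} $j$ if $\min J\le j<\max J$. We claim that $c(\mathcal P)=0$ unless some block of $\mathcal P$ crosses $j$. To see this, regard the $b(J)$ as indeterminates, define $m(I)$ by \eqref{INTERVALS}, and set $b(J)=0$ whenever $J$ crosses $j$. Then $m(I)=m(I\cap[1,j])\,m(I\cap[j+1,k])$ for all $I$. The right-hand side of \eqref{CUMDEF} is the coefficient of $x_1\cdots x_k$ in
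\[
\log\sum_Im(I)\prod_{i\in I}x_i,
\]
computed modulo $x_1^2,\ldots,x_k^2$. This logarithm is now the sum of a polynomial in $x_1,\ldots,x_j$ and a polynomial in $x_{j+1},\ldots,x_k$, so the coefficient is zero. Distinct partitions give distinct monomials in the remaining indeterminates, and the claim follows.

Hence, if $c(\mathcal P)\ne0$, every $j<k$ is crossed by a block of $\mathcal P$, and so
\[
\sum_{J\in\mathcal P}(t_{\max J}-t_{\min J})\ge\sum_{j=1}^{k-1}(t_{j+1}-t_j)=t_k-t_1.
\]
Together with \eqref{CUMB}, this proves the lemma.
\end{proof}

\section{Integral Formulas}\label{Formulas}

In this section $(\pi,\scrH)$ is a unitary representation of $\SL(2,\RR)$, and $T_t=\pi(\exp tY)$. On $\scrH^\infty$ we have
\begin{equation}\label{COMMUTE}
UT_t=e^{-t}T_tU,\qquad T_tV=e^{-t}VT_t.
\end{equation}

\subsection{Differential Equations}
Assume that $\pi$ is irreducible. For $z,\phi\in\scrH^\infty$, put
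\[
y(t)=\langle T_tz,\phi\rangle,\qquad N=(\|z\|+\|Uz\|)\|\phi\|_1.
\]
The relation \eqref{CASIMIR} is the case $\fg=\mathfrak{sl}(2,\RR)$ of the identity in \cite[Lemma 5]{Edwards}. Together with \eqref{COMMUTE}, it gives
\begin{equation}\label{ODE}
y''+y'-\omega y=\psi,\qquad\psi(t)=-\langle VUT_tz,\phi\rangle=e^{-t}\langle T_tUz,V\phi\rangle.
\end{equation}
In particular $|\psi(t)|\le Ne^{-t}$. Here the smoothness of $z$ along $U$ takes the place of the smoothness of the density on the horosphere in \cite{Edwards}.

Let $\lambda_\pm=-\frac12\pm\sqrt{\omega+\frac14}$, where the square root has non-negative real part, and put $y_\pm=y'-\lambda_\mp y$. Then \eqref{ODE} becomes
\begin{equation}\label{FIRSTORDER}
y_\pm'=\lambda_\pm y_\pm+\psi.
\end{equation}
The initial values are bounded uniformly in $\omega$. Indeed,
\[
|\omega|\|\phi\|^2=|\langle\Omega\phi,\phi\rangle|\le\|Y\phi\|^2+\|Y\phi\|\|\phi\|+\|U\phi\|\|V\phi\|\le2\|\phi\|_1^2
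\]
and $|\lambda_\pm|\le1+|\omega|^{1/2}$, so $|\lambda_\pm|\|\phi\|\le3\|\phi\|_1$. Since $y'(0)=-\langle z,Y\phi\rangle$, it follows that
\begin{equation}\label{INITIAL}
|y(0)|\le N,\qquad|y_\pm(0)|\le4N.
\end{equation}

\subsection{Burger's Formula}
It is essential for us that both terms on the left-hand side below are bounded by the same quantity.

\begin{prop}\label{Burger}
If $\pi$ has gap $\delta$, then for all $z\in\scrH^\infty$ and $t\ge0$,
\[
\|T_tz\|_{-1}+\|T_tYz\|_{-1}\ll(1+t)e^{-\delta t}(\|z\|+\|Uz\|),
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
Since $y'(t)=\langle T_tYz,\phi\rangle$, we must show that $|y(t)|+|y'(t)|\ll(1+t)e^{-\delta t}N$. By the direct integral decomposition and the Cauchy--Schwarz inequality, we may assume that $\pi$ is irreducible and non-trivial, with $\omega\notin(\delta^2-\delta,0)$. Then $\operatorname{Re}\lambda_-\le-\frac12\le-\delta$, and either $\operatorname{Re}\lambda_+\le-\delta$ or $\lambda_+\ge0$.

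If $\operatorname{Re}\lambda_\pm\le-\delta$, we solve \eqref{FIRSTORDER} from $0$:
\[
y_\pm(t)=e^{\lambda_\pm t}y_\pm(0)+\int_0^te^{\lambda_\pm(t-s)}\psi(s)\,ds.
\]
If $\lambda_+\ge0$, we use that $y_+(t)=\langle T_t(Y-\lambda_-)z,\phi\rangle$ tends to zero as $t\to\infty$, by the Howe--Moore theorem. Thus
\[
y_+(t)=-\int_t^\infty e^{\lambda_+(t-s)}\psi(s)\,ds.
\]
In all cases, \eqref{INITIAL}, the bound $|\psi(s)|\le Ne^{-s}$, and $\delta\le\frac12$ give
\[
|y_\pm(t)|\le6Ne^{-\delta t}.
\]
Solving $y'=\lambda_-y+y_+$ from $0$, we now obtain $|y(t)|\le(1+6t)Ne^{-\delta t}$.

It remains to bound $y'$. Note that $|\lambda_\pm|\le\frac12+\frac12|\lambda_+-\lambda_-|$. If $|\lambda_+-\lambda_-|\le1$, then $|y'|\le|y|+|y_+|$. Otherwise $|\lambda_\pm|\le|\lambda_+-\lambda_-|$, and
\[
|y'|=\Big|\frac{\lambda_+y_+-\lambda_-y_-}{\lambda_+-\lambda_-}\Big|\le|y_+|+|y_-|.\qedhere
\]
\end{proof}

\section{Sobolev Inequalities}\label{Sobolev}

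\subsection{Anisotropic Norms}
We return to the setting of Section \ref{RepSec}. Let $\fu$ be a subalgebra of the Lie algebra, with basis $U_1,\ldots,U_d$. For a word $\mathbf j=(j_1,\ldots,j_l)$, put $|\mathbf j|=l$ and $U_{\mathbf j}=U_{j_1}\cdots U_{j_l}$. For $s\in\ZZ$ and $\ell\ge0$, define
\[
\|v\|_{s,\ell}=\sum_{0\le|\mathbf j|\le\ell}\|U_{\mathbf j}v\|_s\qquad(v\in\scrH^\infty).
\]

\begin{lem}\label{Inverse}
For $s$ as in \eqref{ELLIPTIC}, we have $\|\Delta^{-1}v\|_{s+2,\ell}\ll_{s,\ell}\|v\|_{s,\ell}$.
\end{lem}

\begin{proof}
Let $w=\Delta^{-1}v$. Iterated commutators of $\Delta$ with elements of $\fu$ have order at most two. Hence
\[
\Delta U_{\mathbf j}w=U_{\mathbf j}v+\sum_{|\mathbf i|<|\mathbf j|}D_{\mathbf i,\mathbf j}U_{\mathbf i}w,
\]
where each $D_{\mathbf i,\mathbf j}$ has order at most two. By \eqref{ELLIPTIC} and \eqref{ORDER},
\[
\|U_{\mathbf j}w\|_{s+2}\ll\|U_{\mathbf j}v\|_s+\sum_{|\mathbf i|<|\mathbf j|}\|U_{\mathbf i}w\|_{s+2}.
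\]
The lemma follows by induction on $|\mathbf j|$.
\end{proof}

\begin{lem}\label{Product}
Let $\scrH=L^2(X)$ and $m,\ell\ge0$. For $f\in C_b^\infty(X)$ and $v\in\scrH^\infty$,
\[
\|fv\|_{-m,\ell}\ll_{m,\ell}\|f\|_{C^{m+\ell}}\|v\|_{-m,\ell}.
\]
Moreover, $\|Qv\|_{-m,\ell}\le\|v\|_{-m,\ell}$, $\big|\int_Xv\,d\mu\big|\le\|v\|_{-m,\ell}$, and $\|1\|_{-m,\ell}=1$.
\end{lem}

\begin{proof}
The Leibniz rule gives $\|\bar f\phi\|_m\ll\|f\|_{C^m}\|\phi\|_m$, and so $\|fv\|_{-m}\ll\|f\|_{C^m}\|v\|_{-m}$. We apply this to each term of the Leibniz expansion of $U_{\mathbf j}(fv)$. The other assertions hold because $Q$ is an orthogonal projection commuting with the group, and all derivatives of $1$ vanish.
\end{proof}

\subsection{Contraction}
For $\SL(2,\RR)$ we take $\fu=\RR U$ and use the single norm
\[
\|v\|_*=\|v\|_{-1,2}=\|v\|_{-1}+\|Uv\|_{-1}+\|U^2v\|_{-1}.
\]

\begin{prop}\label{Contraction}
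Let $(\pi,\scrH)$ be a unitary representation of $\SL(2,\RR)$ with gap $\delta$. Then
\[
\|T_tv\|_*\ll(1+t)e^{-\delta t}\|v\|_*\qquad\forall v\in\scrH^\infty,\ t\ge0,
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
Let $w=\Delta^{-1}v$, where $\Delta=1-Y^2-U^2-V^2$. By Lemma \ref{Inverse},
\[
\|w\|_1+\|Uw\|_1+\|U^2w\|_1\ll\|v\|_*.
\]
We have $v=z_0+Yz_1+Vz_2$, where
\[
z_0=w-U^2w,\qquad z_1=-Yw,\qquad z_2=-Vw.
\]
Since $\|U^3w\|\le\|U^2w\|_1$ and $UYw=YUw-Uw$,
\[
\|z_0\|+\|Uz_0\|+\|z_1\|+\|Uz_1\|+\|z_2\|\ll\|v\|_*.
\]
Proposition \ref{Burger} applies to $T_tz_0$ and $T_tYz_1$. For the last term, \eqref{COMMUTE} gives
\[
\|T_tVz_2\|_{-1}=e^{-t}\|VT_tz_2\|_{-1}\le e^{-t}\|z_2\|.
\]
Consequently
\begin{equation}\label{BOTTOM}
\|T_tv\|_{-1}\ll(1+t)e^{-\delta t}\|v\|_*.
\end{equation}

Next, \eqref{COMMUTE} shows that $\|T_{-t}\phi\|_1\le e^t\|\phi\|_1$. So $T_t$ has norm at most $e^t$ with respect to $\|\cdot\|_{-1}$, and
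\begin{equation}\label{TOP}
\|U^2T_tv\|_{-1}=e^{-2t}\|T_tU^2v\|_{-1}\le e^{-t}\|v\|_*.
\end{equation}
Finally, Taylor's formula
\[
Uz=\pi(\exp U)z-z-\int_0^1(1-s)\pi(\exp sU)U^2z\,ds
\]
gives $\|Uz\|_{-1}\ll\|z\|_{-1}+\|U^2z\|_{-1}$. We take $z=T_tv$ and use \eqref{BOTTOM} and \eqref{TOP}.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{Proof1}

\subsection*{Proof of Theorem \ref{main1}}
We may assume that $f_i\in C_b^\infty(X)$. Write $a_i=\exp H_i$, and apply Lemma \ref{Root} to a difference $H_i-H_j$ of maximal norm. This gives a root $\alpha$ with $|Y_\alpha|=1$ such that the numbers $t_i=\alpha(H_i)$ satisfy $\max_it_i-\min_it_i=\log\fM$. Cumulants are symmetric, so we may assume that
\[
t_1\le\cdots\le t_k,\qquad e^{t_k-t_1}=\fM.
\]
Let $\SL(2,\RR)$ act on $X$ through $\iota_\alpha$. Then
\[
F_i:=a_if_i=T_{t_i}h_i,\qquad\text{where }h_i=\exp(H_i-t_iY_\alpha)f_i.
\]
Since $H_i-t_iY_\alpha\in\ker\alpha$, the derivatives of $h_i$ along $\SL(2,\RR)$ have the same supremum norms as those of $f_i$. This holds however large $H_i-t_iY_\alpha$ may be.

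We now apply Section \ref{Sobolev} to this action of $\SL(2,\RR)$. By Lemma \ref{Product}, Lemma \ref{Gap}, and Proposition \ref{Contraction}, there is a constant $C_0=C_0(G,\delta,\gamma)\ge1$ such that, for all smooth vectors $v$ and all $s\ge0$,
\begin{equation}\label{TWOSTEPS}
\|h_iv\|_*\le C_0\|f_i\|_{C^3}\|v\|_*,\qquad\|T_sQv\|_*\le C_0e^{-\gamma s}\|v\|_*.
\end{equation}
Let $I=\{i_1<\cdots<i_p\}$ and $s_l=t_{i_{l+1}}-t_{i_l}\ge0$. The operators $T_t$ preserve products and integrals and commute with $Q$. Hence
\begin{equation}\label{CHAIN}
b(I)=\int_Xh_{i_1}T_{s_1}Q\Big(h_{i_2}T_{s_2}Q\big(\cdots T_{s_{p-1}}Q(h_{i_p}\cdot1)\big)\Big)\,d\mu.
\end{equation}
We start from $\|1\|_*=1$, apply \eqref{TWOSTEPS} from the inside outwards, and bound the integral by the norm $\|\cdot\|_*$ of the integrand. The result is
\[
|b(I)|\le e^{-\gamma(t_{i_p}-t_{i_1})}\prod_{i\in I}C_0^2\|f_i\|_{C^3}.
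\]
Lemma \ref{Boolean} now gives \eqref{MAINCUM}, with $C=4C_0^2$.

To deduce \eqref{MAINMIX}, we use \eqref{MOMENTS}. The partition into singletons contributes $\prod_i\int_Xf_i\,d\mu$. Any other partition $\mathcal P$ has a block with at least two elements, so by \eqref{MAINCUM} it contributes at most
\[
C^k\,\fN^{-\gamma}\prod_{I\in\mathcal P}|I|!\prod_{i=1}^k\|f_i\|_{C^3}.
\]
Summing by means of \eqref{COUNT} proves \eqref{MAINMIX}, with $2C$ in place of $C$.\qed

\begin{remark}
If all the $f_i$ have mean zero, the exponent even grows with $k$. Indeed, comparing volumes shows that $p\ge2$ points of $\fa$ at mutual distance at least $\log\fN$ have diameter at least $\frac13p^{1/r}\log\fN$. Only partitions without singletons contribute to \eqref{MOMENTS}, and $\sum_{I\in\mathcal P}|I|^{1/r}\ge k^{1/r}$. So \eqref{MAINMIX} also holds with $\gamma k^{1/r}/3$ in place of $\gamma$.
\end{remark}

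\subsection*{Proof of Corollary \ref{SLn}}
We use the following bound from \cite[Chapter V]{HoweTan} and \cite{Oh}. In a unitary representation of $\SL(n,\RR)$, $n\ge3$, without invariant vectors, all $K$-finite $u,v$ satisfy
\begin{equation}\label{OH}
|\langle\pi(a)u,v\rangle|\ll_\epsilon\|u\|\|v\|\big(\dim\langle\pi(K)u\rangle\dim\langle\pi(K)v\rangle\big)^{1/2}\|a\|^{-\frac12+\epsilon}.
\end{equation}
Summing over $K$-types extends the decay to smooth vectors, cf.\ \cite[Lemma 4]{Edwards}. So every $\delta\in(0,\frac12)$ is a mixing exponent, and the first assertion follows from Theorem \ref{main1}.

Now let $X$ be the space of unimodular lattices in $\RR^n$ and $K=\SO(n)$. Suppose that a bound as in the second assertion holds. As in Remark \ref{rem:sharp}, we then have
\begin{equation}\label{FALSE}
|\Cum(af_1,f_2)|\ll\|f_1\|_{C^m}\|f_2\|_{C^m}\|a\|^{-\gamma}
\end{equation}
for some $\gamma>\frac12$. Let $h(x)$ be the number of non-zero points of the lattice $x$ in the Euclidean unit ball. Then $h\in L^p(X)$ for all $p<n$, by \cite[Lemmas 3.1 and 3.10]{EMM}. Choose a non-negative, bi-$K$-invariant $\chi\in C_c^\infty(G)$ with integral one, and put $f=\pi(\chi)h=\int_G\chi(g)gh\,dg$. Then $f(x)=\sum_{0\ne v\in x}\varphi(v)$, where $\varphi\ge0$ has compact support and equals $1$ near the origin. Rogers' formula \cite{Rogers} gives
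\[
\Cum(af,f)=\sum_{\substack{p\ne0,\ q>0\\\gcd(p,q)=1}}\int_{\RR^n}\varphi(pa^{-1}v)\varphi(qv)\,dv\ge\int_{\RR^n}\varphi(a^{-1}v)\varphi(v)\,dv.
\]
For $a=\operatorname{diag}(M^{1/2},1,\ldots,1,M^{-1/2})$ with $M\ge1$, we have $\|a\|=M$, and the last integral is $\gg M^{-1/2}$.

For $R\ge1$, write $f=f'+f''$ with $f'=\pi(\chi)\min\{h,R\}$. Both parts are $K$-invariant. We have $\|f'\|_{C^m}\ll R$ and $\|f'\|_{L^2}\ll1$, and $h\in L^{5/2}(X)$ gives $\|f''\|_{L^2}\ll R^{-1/4}$. We apply \eqref{FALSE} to $\Cum(af',f')$ and \eqref{OH} to the other three terms, obtaining
\[
M^{-1/2}\ll_\epsilon R^2M^{-\gamma}+R^{-1/4}M^{-1/2+\epsilon}.
\]
With $R=M^{(\gamma-1/2)/4}$ and $\epsilon$ small enough, this fails as $M\to\infty$.\qed

\subsection*{Proof of Corollary \ref{Holder}}
For $n\ge0$, choose a non-negative $\chi_n\in C_c^\infty(G)$ with integral one, supported within distance $2^{-n}$ of $e$, whose derivatives of order $j\le3$ have $L^1$-norm $O(2^{nj})$. Let $\|f\|_{C^\theta}\le1$. Then $\|\pi(\chi_n)f-f\|_\infty\le2^{-n\theta}$. Since the derivatives of $\chi_n$ have integral zero, we also have $\|\pi(\chi_n)f\|_{C^3}\ll2^{n(3-\theta)}$. Telescoping gives $f=\sum_{n\ge0}f^{(n)}$, with
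\[
\|f^{(n)}\|_\infty\ll2^{-n\theta},\qquad\|f^{(n)}\|_{C^3}\ll2^{n(3-\theta)}.
\]
Write $\gamma=\beta\gamma'$ with $0<\beta<\theta/3$ and $\gamma'<\delta$. By \eqref{CUMDEF} and \eqref{COUNT}, we always have $|\Cum(F_1,\ldots,F_k)|\le2^kk!\prod_i\|F_i\|_\infty$. Take the geometric mean of this bound and \eqref{MAINCUM} for $\gamma'$, with weights $1-\beta$ and $\beta$. For $\|f_i\|_{C^\theta}\le1$ this yields
\[
|\Cum(a_1f_1^{(n_1)},\ldots,a_kf_k^{(n_k)})|\le C^kk!\,\fM^{-\gamma}\prod_{i=1}^k2^{n_i(3\beta-\theta)}.
\]
Summing over the $n_i$ proves the analogue of \eqref{MAINCUM}. The analogue of \eqref{MAINMIX} follows as before.\qed

\subsection*{Proof of Corollary \ref{CLT}}
Let $\kappa_k(F)=\Cum(F,\ldots,F)$, with $k$ arguments, and let $\nu$ be the volume of the unit ball of $\fa$. We integrate \eqref{MAINCUM} over $B^k$, using $\log\fM\ge\max_i|H_i-H_1|$ and
\[
\int_{\fa^{k-1}}e^{-\gamma\max_i|J_i|}\,dJ_2\cdots dJ_k=\nu^{k-1}\gamma^{-r(k-1)}\big(r(k-1)\big)!.
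\]
Since $(rk)!\le r^{rk}(k!)^r$, we get $|\kappa_k(S_Bf)|\le C_1^k(k!)^{r+1}|B|$, with $C_1$ independent of $k$ and $B$. Thus, for some $c>0$,
\[
|\kappa_k(Z)|\le(k!)^{1+r}\Lambda^{2-k}\qquad\forall k\ge3,\qquad\text{where }\Lambda=c|B|^{1/2}.
\]
For a random variable of mean zero and variance one, this condition has two standard consequences \cite[Corollary 2.1 and Lemma 2.4]{SS}. The distribution function is within $O_r(\Lambda^{-1/(2r+1)})$ of the normal one, and
\[
\mu(|Z|\ge x)\le2\exp\big(-c_r\min\{x^2,(x\Lambda)^{1/(r+1)}\}\big)
\]
for some $c_r>0$. These are the stated bounds.\qed

\section{One-Parameter Subgroups}\label{Proof2}

We now let $g_t=\exp(tY)$ and $\eta$ be as in Theorem \ref{main2}, and write $T_t=\pi(g_t)$. From here on, Sobolev norms and smooth vectors are those of $G$. Let $\fu$ be the sum of the eigenspaces of $\ad Y$ with positive eigenvalues, with a basis $U_1,\ldots,U_d$ of eigenvectors, and let $U^+=\exp\fu$.

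\subsection{Edwards' Estimate}
For $\chi\in C_c(U^+)$, put $\pi(\chi)=\int_{U^+}\chi(u)\pi(u)\,du$. The result that we need from \cite{Edwards} is the following. There are $m_1,m_2,W$ such that for every $\chi\in C_c^{m_2}(U^+)$, every smooth vector $\phi\in L_0^2(X)$, and every $t\ge0$,
\begin{equation}\label{EDWARDS}
\|\pi(\chi)T_{-t}\phi\|\ll_\chi(1+t)^We^{-\eta t}\|\phi\|_{m_1}.
\end{equation}
In an irreducible representation with rate of decay $\eta$, this is obtained by taking norms in the formula of \cite[Proposition 10]{Edwards}. The constant is independent of the representation, and depends on $\chi$ only through the $L^1$-norms of its derivatives of order at most $m_2$. By \cite[Lemma 3]{Edwards}, almost every irreducible component of $L_0^2(X)$ has rate of decay $\eta$, so \eqref{EDWARDS} holds in $L_0^2(X)$. We may take $m_1$ to be even.

\begin{prop}\label{Lossy}
There exists $p\ge0$ such that for all even $m\ge0$, all $\ell\ge0$, all smooth vectors $v\in L_0^2(X)$, and all $t\ge0$,
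\[
\|T_tv\|_{-m-m_1,\ell}\ll_{m,\ell}(1+t)^We^{-\eta t}\|v\|_{-m,\ell+m+p}.
\]
\end{prop}

\begin{proof}
A sufficiently high power $D$ of $U_1^2+\cdots+U_d^2$ has a local fundamental solution of class $C^{m_2}$ on $U^+$. Cutting it off gives $\chi_1,\chi_2\in C_c^{m_2}(U^+)$ such that $z=\pi(\chi_1)Dz+\pi(\chi_2)z$ for all smooth vectors $z$. Let $p$ be the order of $D$. The adjoint of $\pi(\chi_i)$ is again an operator of the form appearing in \eqref{EDWARDS}. Hence, for smooth $z\in L_0^2(X)$,
\begin{equation}\label{DUAL}
\|T_tz\|_{-m_1}\ll(1+t)^We^{-\eta t}\|z\|_{0,p}.
\end{equation}

We have $U_{\mathbf j}T_t=e^{-c_{\mathbf j}t}T_tU_{\mathbf j}$ with $c_{\mathbf j}\ge0$, so it suffices to treat $\ell=0$. Put $w=\Delta^{-m/2}v$. Repeated use of Lemma \ref{Inverse} gives $\|w\|_{0,m+p}\ll\|v\|_{-m,m+p}$. By the Poincar\'e--Birkhoff--Witt theorem,
\[
\Delta^{m/2}=\sum_{|\mathbf j|\le m}D_{\mathbf j}U_{\mathbf j},
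\]
where each $D_{\mathbf j}$ is a polynomial of degree at most $m$ in eigenvectors of $\ad Y$ with non-positive eigenvalues. The coefficients of $\Ad(g_t)D_{\mathbf j}$ are therefore bounded for $t\ge0$. Since
\[
T_tv=\sum_{|\mathbf j|\le m}(\Ad(g_t)D_{\mathbf j})T_tU_{\mathbf j}w,
\]
it follows from \eqref{ORDER} and \eqref{DUAL} that
\[
\|T_tv\|_{-m-m_1}\ll\sum_{|\mathbf j|\le m}\|T_tU_{\mathbf j}w\|_{-m_1}\ll(1+t)^We^{-\eta t}\|w\|_{0,m+p}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
We may assume that $f_i\in C_b^\infty(X)$ and $t_1\le\cdots\le t_k$. Put $L=t_k-t_1$. For $0\le j\le k$, define
\[
\|v\|_{(j)}=\|v\|_{-jm_1,\,(k-j)(km_1+p)},
\]
and let $m=km_1+k(km_1+p)$. By Lemma \ref{Product} and Proposition \ref{Lossy}, for $0\le j<k$ and $0\le s\le L$,
\[
\|f_iv\|_{(j)}\ll_k\|f_i\|_{C^m}\|v\|_{(j)},\qquad\|T_sQv\|_{(j+1)}\ll_k(1+L)^We^{-\eta s}\|v\|_{(j)}.
\]
The centered moments of the functions $F_i=g_{t_i}f_i$ are given by \eqref{CHAIN}, with $h_i=f_i$. Applying the two inequalities alternately, starting from $\|1\|_{(0)}=1$, we get
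\[
|b(I)|\le e^{-\eta(t_{\max I}-t_{\min I})}\prod_{i\in I}C_k(1+L)^W\|f_i\|_{C^m}
\]
for some constant $C_k$. Lemma \ref{Boolean} now gives the bound for the cumulant. The bound for the correlation follows from \eqref{MOMENTS}, since $(1+x)^{kW}e^{-\eta x}\ll(1+x')^{kW}e^{-\eta x'}$ whenever $x\ge x'\ge0$.\qed

\end{document}
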